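\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\veps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
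\newtheorem{assumption}[theorem]{Assumption}

\title{Local Hartree Dynamics of Non-Relativistic\\ Extended Fermi Gases for Arbitrary Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Hartree equation from the many-body dynamics of a three-dimensional non-relativistic Fermi gas at high density. The convergence is local in space, it holds for every fixed time, and the error bounds do not depend on the volume. The pair interaction is smooth, rapidly decaying and superstable. The initial datum can be any gauge-invariant quasi-free state, pure or mixed, with bounded local momentum moments. We assume neither semiclassical commutator estimates nor Weyl-type bounds, so the result applies unconditionally to Fermi seas and thermal states in arbitrarily large traps. The proof has two parts: the propagation of local momentum moments along the many-body evolution, uniformly in the volume, and a linear stability estimate for the fluctuations of the phase space density.
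\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the dynamics of a dense gas of non-relativistic fermions that fills an arbitrarily large region of $\R^3$. The Hamiltonian of $N$ particles is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\frac{\veps^2}{2}\Delta_{x_j}+\veps^3\sum_{i<j}^NV(x_i-x_j),
\end{equation}
acting on antisymmetric wave functions, with $V$ a Schwartz function. At time zero the gas occupies a region $\Lambda$ with density of order $\veps^{-3}\gg1$. A typical example is the ground state, or a thermal state, of free fermions in a trap, which is then switched off. Every particle interacts with about $\veps^{-3}$ others. One therefore expects the one-particle density matrix $\gamma^{(1)}_t$ of the solution of $i\veps\partial_t\psi_t=H_N\psi_t$ to be close to the solution of the Hartree equation
\begin{equation}\label{eq:hartree}
i\veps\partial_t\omega_t=[h_t,\omega_t],\qquad h_t=-\frac{\veps^2}{2}\Delta+\veps^3V*\varrho_t,\qquad\varrho_t(x)=\omega_t(x;x).
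\end{equation}
To justify (\ref{eq:hartree}) for bulk matter, the error in a region of unit size must be small when $\veps$ is small, no matter how large $|\Lambda|\simeq\veps^3N$ is.

Most of the literature treats the mean-field regime $|\Lambda|\simeq1$. There, the Vlasov equation was derived in \cite{NS,Sp}. The Hartree equation was derived in \cite{EESY} for short times, and in \cite{BPS,PP} for all times. Mixed states were considered in \cite{BJPSS} and singular interactions in \cite{PRSS,CLS}. Starting with \cite{BPS}, results in strong topologies have relied on semiclassical commutator estimates for the initial datum. Proving such estimates is a problem of its own; see \cite{FM,CLLS}.

Extended gases were studied by Fresta, Porta and Schlein. In \cite{FPS1} they bounded the Hilbert--Schmidt norm of $\gamma_t^{(1)}-\omega_t$ by $C(\veps N)^{1/2}$, uniformly in $\Lambda$. This controls the error on average over the whole gas. For the Hamiltonian (\ref{eq:HN}) their bound holds for short times; it holds for all times if the kinetic energy is replaced by $\sqrt{1-\veps^2\Delta}$. In \cite{FPS2} they obtained convergence of local observables, with relative error at best $\veps$. That result is again for the pseudo-relativistic dispersion, and it is conditional on a local Weyl-type estimate for the trap. Two problems were thus left open for (\ref{eq:HN}): to go beyond short times, and to prove local convergence. As explained in \cite{FPS2}, the obstacle is the same in both cases. Velocities are unbounded, so particles from a huge region could gather in a small one, and the conservation of the total energy does not rule this out.

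Here we solve both problems for superstable interactions. Theorem \ref{thm:main} states that, for all $T,\delta>0$, $|t|\le T$ and $z\in\R^3$,
\begin{equation}\label{eq:intro}
\big\|\W_z(\gamma_t^{(1)}-\omega_t)\W_z\big\|_{\tr}\le C\veps^{-3+\frac12-\delta},\qquad
\big|\tr\cO_z(\gamma_t^{(1)}-\omega_t)\big|\le C\veps^{-3+\frac32-\delta}.
\end{equation}
The weight $\W_z$ and the smooth observable $\cO_z$ are localized within distance of order one from $z$, where there are about $\veps^{-3}$ particles. The constant $C$ does not depend on $\veps$, $z$ or $\Lambda$. The second bound holds in the stronger form of a law of large numbers. The only quantitative hypothesis on the initial quasi-free state is a bound on its local momentum moments. We verify it for trapped gases at zero and at positive temperature.

The first part of the proof, Theorem \ref{thm:moments}, shows that the local momentum moments of the many-body state remain bounded, uniformly in $\Lambda$ and $\veps$. The mechanism is the following. A particle with momentum $R\gg1$ explores a ball of radius $R$ in unit time, and the energy in this ball is normally of order $R^3$. Since the force is a gradient, the energy of the particle changes only through the motion of the other particles. An interaction Morawetz estimate bounds this change by $R^{-1}$ times the energy in the ball, that is by $R^2$. Hence it takes a time of order one to double the momentum. Conversely, the energy in the ball can become much larger than $R^3$ only if particles faster than $R$ carry it there. We turn these two statements into a closed system of linear inequalities, indexed by the dyadic scale $R$. They are expressed through a many-body Husimi measure, built from coherent states with a Bessel profile. With this profile the potential energy has an exact upper symbol, which is needed because $R$ can be arbitrarily large compared with $1/\veps$.

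The second part is a stability estimate. The fluctuations around the Hartree solution obey a quadratic equation, and the local density is not a bounded operator. We observe that the \emph{deficit} of particles in a phase space cell nevertheless satisfies a linear inequality. Indeed, when there is a deficit, the cell contains fewer particles than in the Hartree state. The excess of particles is then controlled by the deficit, by conservation of mass. This argument needs no regularity of $\omega_t$, which is why commutator estimates play no role.

Several ingredients come from earlier work. Local energy bounds for superstable interactions go back to Fritz and Dobrushin \cite{FD}. The classical infinite dynamics in three dimensions was constructed by Caglioti, Marchioro and Pulvirenti \cite{CMP}, who combined such bounds with time averages along fast trajectories; see also \cite{CMS} and, for the Vlasov equation with infinite mass, \cite{CCMP}. Theorem \ref{thm:moments} is a quantum counterpart of their estimates, in a setting where trajectories and maximal velocities are not available. Morawetz functionals of the kind used below appear in \cite{LP,CKSTT}. The equation for the fluctuations is the equation for the quantum empirical measure of Golse and Paul \cite{GP}, and the factorization of $V$ as a convolution is taken from \cite{FPS1,FPS2}. Husimi measures were used for mean-field fermions in \cite{CLL}. The Hartree equation at positive density was studied in \cite{LS}, for perturbations of homogeneous states with finite relative energy. Volume-independent propagation bounds for non-relativistic continuum fermions were obtained with an ultraviolet cutoff in \cite{GNRS,HLS}. Lemm, Lu and Singh \cite{LLS} recently removed the cutoff in one dimension; they also adapt the localization length to the momentum.

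Section \ref{sec:main} contains the setting and the results. Section \ref{sec:tools} introduces the Husimi measure and the fluctuation fields. We prove Theorem \ref{thm:moments} in Section \ref{sec:moments}, and Theorem \ref{thm:main} in Section \ref{sec:proofmain}. Appendix \ref{app:initial} contains a large deviation bound for the initial local energy, and in Appendix \ref{app:trap} we check our hypothesis for trapped gases.

\section{Effective dynamics of quasi-free states}\label{sec:main}

\subsection{Fock space formalism}

We allow for $q\ge1$ spin states; the Hamiltonian (\ref{eq:HN}) corresponds to $q=1$. Let
\[
0<\veps\le1,\qquad\lambda=\veps^3/q,\qquad p=-i\veps\nabla,\qquad\jap{x}=(1+|x|^2)^{1/2}.
\]
On the fermionic Fock space over $L^2(\R^3)\otimes\mathbb{C}^q$, with number operator $\cN$, we consider
\[
\cH=\bigoplus_{N\ge0}\Big(\sum_{j=1}^N\frac{p_j^2}{2}+\lambda\sum_{i<j}^NV_{ij}\Big),\qquad V_{ij}=V(x_i-x_j).
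\]
For an operator $A$ on $L^2(\R^3)$ we define the rescaled second quantization
\[
\Gamma(A)=\lambda\,d\Gamma(A\otimes1)=\lambda\sum_jA_j .
\]
The canonical anticommutation relations give
\begin{equation}\label{eq:pauli}
[\Gamma(A),\Gamma(B)]=\lambda\Gamma([A,B]),\qquad\|\Gamma(A)\|\le\veps^3\|A\|_{\tr}.
\end{equation}

Let $0\le\omega\le1$ be a trace class operator on $L^2(\R^3)$. We denote by $\rho$ the quasi-free state with one-particle density matrix $\omega\otimes1$ and no pairing. It commutes with $\cN$, and it is a Slater determinant when $\omega$ is a projection. We write
\[
\jap{X}_t=\tr X e^{-i\cH t/\veps}\rho\, e^{i\cH t/\veps}
\]
and we define the spin-averaged one-particle density matrix by $\jap{\Gamma(A)}_t=\veps^3\tr A\gamma_t^{(1)}$. Finally, $\omega_t$ is the solution of (\ref{eq:hartree}) with $\omega_0=\omega=\gamma_0^{(1)}$. It exists for all times, because $V$ is bounded and $\tr\omega<\infty$. We have $\omega_t=U(t;0)\,\omega\, U(0;t)$, where $U(t;s)$ is the unitary propagator of $h_t$.

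\subsection{Main result}

Below, $\square$ runs over the cubes $j+[0,1)^3$, $j\in\mathbb{Z}^3$.

\begin{assumption}[Superstability]\label{ass:V}
The potential $V\in\mathcal{S}(\R^3)$ is real and even. There is $c>0$ such that, for all finite positive measures $\nu$ on $\R^3$,
\[
\iint V(x-y)\,d\nu(x)d\nu(y)\ge c\sum_\square\nu(\square)^2 .
\]
\end{assumption}

For Schwartz functions this is equivalent to Ruelle's condition \cite{Ru}. It holds, for instance, if $V=V_1+V_2$ with $V_1\ge0$, $\hat V_2\ge0$ and $V_1(0)+\hat V_2(0)>0$.

The local momentum moments of an operator $\gamma\ge0$ are
\[
M_k(\gamma)=\sup_{z\in\R^3}\,\veps^3\sum_{|\alpha|\le k}\big\|\one_{B_1(z)}\,p^\alpha\gamma^{1/2}\big\|_{\mathrm{HS}}^2 .
\]

\begin{assumption}[Bounded Local Moments]\label{ass:omega}
We have $0\le\omega\le1$ and $M_k(\omega)\le C_k$ for all $k\in\N$. Moreover, $\|p^\alpha\omega^{1/2}\|_{\mathrm{HS}}<\infty$ for all $\alpha\in\N^3$.
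\end{assumption}

The last condition says that the system is finite. It is only qualitative: these norms, and in particular $\tr\omega$, do not enter our bounds. We set $\W_z=\jap{\hat x-z}^{-8}$, and we denote by $\Op(a)$ the Weyl quantization of $a(x,v)$ with Planck constant $\veps$.

\begin{theorem}[Local Derivation of the Hartree Equation for All Times]\label{thm:main}
Let Assumptions \ref{ass:V} and \ref{ass:omega} hold, and let $T,\delta>0$. There is a constant $C$, depending only on $T,\delta,V$ and on finitely many $C_k$, such that
\begin{equation}\label{eq:main1}
\big\|\W_z(\gamma_t^{(1)}-\omega_t)\W_z\big\|_{\tr}\le C\veps^{-3+\frac12-\delta}
\end{equation}
for all $|t|\le T$ and $z\in\R^3$. Furthermore, let $\cO\in C^\infty(\R^6)$ be real, with $|\partial^\alpha\cO(x,v)|\le C_\alpha\jap{x}^{-4}$ for all $\alpha$, and let $\cO_z=\Op(\cO(x-z,v))$. Then, with $C$ depending also on $\cO$,
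\begin{equation}\label{eq:main2}
\big|\tr\cO_z(\gamma_t^{(1)}-\omega_t)\big|\le\Big\langle\Big|\frac1q\,d\Gamma(\cO_z\otimes1)-\tr\cO_z\omega_t\Big|\Big\rangle_t\le C\veps^{-3+\frac32-\delta}.
\end{equation}
\end{theorem}

\begin{remark}
(i) The point $z$ is arbitrary. It need not lie in the bulk of the gas.

(ii) Up to $\veps^{-\delta}$, the right-hand side of (\ref{eq:main2}) is the square root of the local number of particles, which is the size of thermal fluctuations. We do not claim that the exponent in (\ref{eq:main1}) is optimal, and we do not track the dependence of $C$ on $T$.

(iii) In two respects our hypotheses are more restrictive than those of \cite{FPS1,FPS2}: the interaction has to be superstable, and the initial state is exactly quasi-free.
\end{remark}

The main input for Theorem \ref{thm:main} is the following a priori bound, which excludes the concentration of particles and of energy. It does not require $\veps$ to be small.

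\begin{theorem}[Propagation of Local Moments]\label{thm:moments}
Let Assumptions \ref{ass:V} and \ref{ass:omega} hold. For all $j\in\N$ and $T>0$ there is a constant $C$, depending only on $j,T,V$ and on finitely many $C_k$, such that
\[
M_j(\gamma_t^{(1)})+M_j(\omega_t)\le C\qquad\text{for all }|t|\le T.
\]
\end{theorem}

Equilibrium states in large traps satisfy our hypothesis.

\begin{proposition}[Local Moments of Equilibrium States]\label{prop:trap}
Let $\beta_0>0$, $\mu\in\R$ and $H=p^2/2+V_{\mathrm{ext}}$. Suppose that $V_{\mathrm{ext}}\ge0$ is smooth, that $\partial^\alpha V_{\mathrm{ext}}$ is bounded for all $|\alpha|\ge2$, and that $e^{-\beta_0V_{\mathrm{ext}}/2}\in L^1(\R^3)$. Then
\[
\omega=\one(H\le\mu)\qquad\text{and}\qquad\omega=\frac{1}{1+e^{\beta(H-\mu)}},\quad\beta\ge\beta_0,
\]
satisfy Assumption \ref{ass:omega}. The constants $C_k$ depend only on $\beta_0$, $\mu$ and $\|\partial^\alpha V_{\mathrm{ext}}\|_\infty$, $|\alpha|\ge2$.
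\end{proposition}

For example, $V_{\mathrm{ext}}$ can be a mollification of $\mathrm{dist}(x,\Lambda)^2$, where $\Lambda$ is any bounded convex set. The constants are then independent of $\Lambda$. The proof is given in Appendix \ref{app:trap}.

From now on we consider $0\le t\le T$; negative times follow by complex conjugation. Constants never depend on $\veps$, $q$, $z$, on the number of particles, or on the scale $R$ introduced below. We write $X\asymp Y$ if $C^{-1}Y\le X\le CY$.

\section{Phase space representation}\label{sec:tools}

\subsection{Symbols and coherent states}

Points of $\R^6$ are denoted by $\zeta=(x,v)$. We use symbols of $r\le3$ particles. An order function with exponent $N_0$ is a function $m>0$ on $\R^{6r}$ such that $m(\zeta)\le C\jap{\zeta-\zeta'}^{N_0}m(\zeta')$. We write $a\in S(m)$ if $|\partial^\alpha a|\le C_\alpha m$ for all $\alpha$. Both $a$ and $m$ may depend on parameters, but the constants may not. Linear combinations of order functions with positive coefficients are order functions with the same constants. If $a\in S(m)$ and $b\in S(m')$, then $\Op(a)\Op(b)$ has symbol in $S(mm')$ and $[\Op(a),\Op(b)]$ has symbol in $S(\veps mm')$ \cite[Theorem 4.18]{Zw}.

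Let $\ell$ be a large integer, and let $\phi$ be the convolution kernel of $(1-\Delta)^{-\ell}$ on $\R^3$. It is of class $C^{2\ell-4}$, and it equals $e^{-|x|}$ times a polynomial in $|x|$ with positive coefficients. Hence
\begin{equation}\label{eq:phi}
\int\phi=1,\qquad0<\phi(x)\le Ce^{-|x|/2},\qquad|\partial^\alpha\phi|\le C\phi\quad\text{for }|\alpha|\le\ell .
\end{equation}
For a constant $s_0\in(0,1]$, to be chosen later, we define coherent states and the associated positive quantization by
\[
\psi_\zeta(y)=(s_0\veps)^{-3/4}\,\phi\Big(\frac{y-x}{\sqrt{s_0\veps}}\Big)^{1/2}e^{iv\cdot y/\veps},\qquad
\Op^+(a)=\int\frac{d\zeta}{(2\pi\veps)^3}\,a(\zeta)\,|\psi_\zeta\rangle\langle\psi_\zeta| .
\]
For several particles we take tensor products. By Plancherel's theorem, if $a$ depends only on the positions, then $\Op^+(a)$ is the multiplication operator
\begin{equation}\label{eq:exact}
\Op^+(a)=\prod_i(1-s_0\veps\Delta_{x_i})^{-\ell}\,a .
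\end{equation}
The inverse of this map is a differential operator. This is the reason for our choice of $\psi_\zeta$. We denote by $W$ the Wigner function of $\psi_0^{\otimes r}$. It is even and has integral one.

\begin{lemma}\label{lem:calc}
Given $N_0$, the following holds if $\ell$ is large enough, for all order functions with exponent $N_0$.
\begin{itemize}
\item[(i)] We have $\Op^+(a)=\Op(a*W)$. If $a\in S(m)$, then $a*W\in S(m)$. If $\nabla a\in S(m)$, then $a*W-a\in S(\sqrt\veps\,m)$.
\item[(ii)] If $a\in S(m)$ is real, then $\pm\Op(a)\le C\Op^+(m)$. In particular, for $r=1$ and any $a\in S(m)$, we have $\veps^3\|\Op(a)\|_{\tr}\le C\int m$.
\item[(iii)] The operator $\frac i\veps[p_j^2/2,\Op(a)]$ has symbol $v_j\cdot\nabla_{x_j}a$. Let $g$ be a function of the positions. If $\nabla_{x_j}g\in S(m_j)$ and $\nabla_{v_j}a\in S(m_j')$, then $\frac i\veps[g,\Op(a)]$ has symbol in $S(\sum_jm_jm_j')$, where $j$ runs over the particles on which $g$ depends. If $\nabla g\in S(m)$ and $\nabla_v^3a\in S(m')$, this symbol equals $-\nabla g\cdot\nabla_va$ modulo $S(\veps^2mm')$.
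\end{itemize}
Each of these estimates uses a finite number of derivatives of the symbols, independent of $\ell$.
\end{lemma}

\begin{proof}
We have $W=\veps^{-3r}W_1(\cdot/\sqrt\veps)$ with $W_1$ independent of $\veps$. By (\ref{eq:phi}), any given number of derivatives of $W_1$ decay at any given polynomial rate if $\ell$ is large. This proves (i).

For (ii) we use almost diagonalization, as in \cite{Gr}. With $\mathsf{J}$ the symplectic matrix,
\[
|\jap{\psi_\zeta,\Op(a)\psi_{\zeta'}}|=\Big|\int d\zeta''\,a\Big(\frac{\zeta+\zeta'}2+\sqrt\veps\,\zeta''\Big)W_1(\zeta'')\,e^{i\zeta''\cdot\mathsf{J}(\zeta-\zeta')/\sqrt\veps}\Big| .
\]
Integrating by parts $N_0+19$ times, we bound this by $C\sqrt{m(\zeta)m(\zeta')}\,\jap{(\zeta-\zeta')/\sqrt\veps}^{-19}$. We insert $\Op^+(1)=1$ on both sides of $\Op(a)$ and apply Schur's test, using $6r\le18$. The trace norm bound follows because $\pm A\le B$ implies $\|A\|_{\tr}\le\tr B$.

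The first claim in (iii) is a direct computation. Next, the symbol of $\frac i\veps[g,\Op(a)]$ is
\[
-\int_{-1/2}^{1/2}ds\;e^{is\veps\nabla_y\cdot\nabla_v}\big(\nabla g(y)\cdot\nabla_va(x,v)\big)\Big|_{y=x},
\]
as one checks for plane waves $g$. The operators $e^{is\veps\nabla_y\cdot\nabla_v}$ are bounded on the symbol classes, uniformly in $s\veps$ \cite[Theorem 4.17]{Zw}. This gives the second claim. The third follows by Taylor expansion in $s$, since the linear term has integral zero.
\end{proof}

For $\ell$ large, depending on $j$, and for every $\gamma\ge0$, we have
\begin{equation}\label{eq:equiv}
\sup_z\,\veps^3\tr\Op^+\big(\jap{x-z}^{-4}\jap{v}^{2j}\big)\gamma\asymp M_j(\gamma).
\end{equation}
The upper bound follows from Plancherel's theorem in $v$, the Leibniz rule and (\ref{eq:phi}). The lower bound follows from Lemma \ref{lem:calc}(ii), applied to the operators $p^\alpha\jap{\hat x-z}^{-4}p^\alpha$.

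\subsection{The Husimi measure}

Let $F$ be a symmetric function of a finite configuration $Z=(\zeta_1,\dots,\zeta_N)$. We define $\Op^+(F)$ on each sector of the Fock space, acting trivially on the spins. The formula
\[
\E_tF=\jap{\Op^+(F)}_t
\]
defines a probability measure $\PP_t$ on finite configurations.

Lemma \ref{lem:calc}(ii) will be used in the following form. Let $I$ be a set of at most three particles, and let $Z^I$ be the configuration of the remaining ones. Suppose that a real function $a(Z)$, viewed as a function of $(\zeta_i)_{i\in I}$, belongs to $S(m(\cdot,Z^I))$ uniformly in $Z^I$. Let $A$ be obtained from $a$ by Weyl quantization in the particles in $I$, and by positive quantization in all the others. Then
\begin{equation}\label{eq:cond}
\pm A\le C\Op^+(m),
\end{equation}
with $C$ independent of $N$. Indeed, the inequality holds for fixed $Z^I$, and it is preserved by integration against the coherent projections of the other particles.

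We also need that, for each fixed system, for all $j$, and for $\ell$ large depending on $k$,
\begin{equation}\label{eq:finite}
\sup_{t\le T}\E_t\Big[N^j\sum_i\jap{v_i}^{2k}\Big]<\infty .
\end{equation}
At $t=0$ this follows from Wick's theorem and Assumption \ref{ass:omega}. In the $N$-particle sector, the derivatives of the potential with respect to $x_1$ are bounded by $CN$. By induction on $k$, this gives $\|\jap{p_1}^k\psi_t\|\le C(1+Nt)^k\|\jap{p_1}^k\psi_0\|$ for solutions of the Schr\"odinger equation, and (\ref{eq:finite}) follows. These bounds also justify the time derivatives taken below. We compute them in each sector, and we sum over $N$ after integrating in time.

\subsection{Fluctuation fields}

For self-adjoint $A$ we define
\[
D_t(A)=\Gamma(A)-\veps^3\tr A\omega_t .
\]
By Wick's theorem,
\begin{equation}\label{eq:var}
\jap{D_0(A)}_0=0,\qquad\jap{D_0(A)^2}_0=\lambda\veps^3\tr A\omega A(1-\omega).
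\end{equation}
The next identity is a form of the equation derived in \cite{GP}. We write $\mathrm{Re}\,X=(X+X^*)/2$.

\begin{lemma}\label{lem:evol}
Suppose that $V(x-x')=\int d\mathfrak{m}(y)f_y(x)g_y(x')$, with real functions $f_y,g_y$. Then
\begin{equation}\label{eq:evol}
\frac{d}{dt}D_t(A_t)+\frac i\veps[\cH,D_t(A_t)]=D_t\Big(\partial_tA_t+\frac i\veps[h_t,A_t]\Big)+\int d\mathfrak{m}(y)\,\mathrm{Re}\Big(\Gamma\Big(\frac i\veps[f_y,A_t]\Big)D_t(g_y)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Up to a multiple of $\cN$, the interaction equals $(2\lambda)^{-1}\int d\mathfrak{m}\,\Gamma(f_y)\Gamma(g_y)$. By (\ref{eq:pauli}), its commutator with $\Gamma(A)$ is
\[
\frac12\int d\mathfrak{m}(y)\Big(\Gamma([f_y,A])\Gamma(g_y)+\Gamma(f_y)\Gamma([g_y,A])\Big).
\]
Since $V$ is even, we can exchange $f_y$ and $g_y$ in the second term. We then insert $\Gamma(g_y)=D_t(g_y)+\veps^3\tr g_y\omega_t$, and we use $\int d\mathfrak{m}\,f_y\tr g_y\omega_t=V*\varrho_t$ together with (\ref{eq:hartree}).
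\end{proof}

In our applications, the integral in (\ref{eq:evol}) converges in norm on each sector.

\section{Proof of Theorem \ref{thm:moments}}\label{sec:moments}

\subsection{Local energy and fast particles}

We fix an integer $k\ge20$. The exponents of all order functions in this section depend only on $k$, and we choose $\ell$ accordingly. Constants depending on $T$ are denoted by $C_T$.

The letters $R,P$ denote numbers in $\{1,2,4,\dots\}$. For $z\in\R^3$ let
\begin{equation}\label{eq:theta}
\theta(x)=\jap{(x-z)/R}^{-4},\qquad w=\theta^2 .
\end{equation}
Then $\nabla\theta\in S(\theta/R)$ and $\theta(x)\le4\jap{x-x'}^4\theta(x')$. Given a configuration $Z$, we set
\[
\kappa_{ij}=\jap{x_i-x_j}^{-10},\qquad n(x)=\lambda\sum_j\jap{x-x_j}^{-10},\qquad\bar\lambda=\lambda R^{-3},
\]
and we abbreviate $\theta_i=\theta(x_i)$, $w_i=w(x_i)$, $n_i=n(x_i)$.

We truncate the kinetic energy at $Q=R^{17/16}$. Let $\tau(v)=Q^2\tau_0(v/Q)$, where $\tau_0$ is smooth, radial and non-decreasing in $|v|$, equal to $v^2/2$ for $|v|\le1$, and constant for $|v|\ge2$. With a constant $B_0$, let
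\[
e(\zeta)=w(x)(B_0+\tau(v)),\qquad u(x,x')=\theta(x)\theta(x')V(x-x'),
\]
and let $\tilde u=(1-s_0\veps\Delta_x)^\ell(1-s_0\veps\Delta_{x'})^\ell u$. By (\ref{eq:exact}), $\Op^+(\tilde u)=u$. The local energy per unit volume on scale $R$ is
\[
\cE=\cE_R=1+\bar\lambda\sum_ie(\zeta_i)+\bar\lambda\lambda\sum_{i<j}\tilde u(x_i,x_j).
\]
With $\sigma(v)=\min(\jap{v}/R,R/\jap{v})^{k+3}$ and $\sigma_i=\sigma(v_i)$, we also introduce
\[
Y_R=\frac\lambda R\sum_iw_i\sigma_i,\qquad\cK=\cK_R=\bar\lambda\sum_iw_i\jap{v_i}^2 .
\]
These are the kinetic energies per unit volume of the particles with momentum of order $R$, and of all particles. The three quantities depend on $z$.

\begin{lemma}\label{lem:coercive}
If $s_0$ is small enough and $B_0$ is large enough, then
\begin{equation}\label{eq:coercive}
\cE-1\asymp\bar\lambda\sum_iw_i\big(\min(\jap{v_i},Q)^2+n_i\big).
\end{equation}
Moreover, for all $x\in\R^3$ and $P\ge R$,
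\begin{gather}
\theta(x)n(x)\le CR^{3/2}\cE^{1/2},\qquad\lambda\sum_j\frac{w_j}{\jap{x-x_j}}\le CR^2\cE^{1/2},\label{eq:nbound}\\
Y_R\le C\cE_R,\qquad\cE_R\le C_1(P/R)^3\cE_P.\label{eq:scales}
\end{gather}
\end{lemma}

\begin{proof}
Let $\nu=\lambda\sum_j\theta_j\delta_{x_j}$ and $\|\nu\|^2=\sum_\square\nu(\square)^2$. By Young's inequality on $\mathbb{Z}^3$,
\[
\lambda\sum_iw_in_i\asymp\|\nu\|^2\asymp\iint\jap{x-x'}^{-4}d\nu(x)d\nu(x').
\]
We have $|\tilde u-u|\le Cs_0\theta(x)\theta(x')\jap{x-x'}^{-4}$ with $C$ independent of $s_0$. For small $s_0$, Assumption \ref{ass:V} therefore gives $\lambda^2\sum_{i,j}\tilde u(x_i,x_j)\asymp\|\nu\|^2$. The terms with $i=j$ contribute at most $C\lambda\sum_iw_i$, which is absorbed by choosing $B_0$ large. This proves (\ref{eq:coercive}), and shows that $\|\nu\|^2\le CR^3\cE$.

The bounds (\ref{eq:nbound}) follow from the Cauchy--Schwarz inequality over the cubes. For the first we use $\theta(x)n(x)\le C\int\jap{x-y}^{-6}d\nu(y)$, and for the second $\int w(y)\jap{x-y}^{-2}dy\le CR$. Finally, (\ref{eq:scales}) follows from (\ref{eq:coercive}), because $R^2\sigma(v)\le\min(\jap{v},R)^2$ and because $w$ and $Q$ increase with $R$.
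\end{proof}

We measure the number of fast particles by
\[
y_R(t)=\sup_z\frac\lambda R\,\E_t\,\#\{i:|x_i-z|\le R,\ R\le\jap{v_i}<2R\}.
\]
The first of our two estimates says that the local energy can only become large because of fast particles.

\begin{proposition}[Growth of the Local Energy]\label{prop:energy}
There are constants $K_T,R_T\ge2$ such that $\pi_R(t):=\sup_z\PP_t(\cE_R>K_T)$ satisfies, for $R\ge R_T$,
\[
\pi_R(t)\le C_TR^{-k}+C_T\int_0^tds\sum_{P\ge R}(P/R)^{18}y_P(s).
\]
\end{proposition}

The second says that fast particles are produced at a rate bounded by the local energy.

\begin{proposition}[Growth of the Number of Fast Particles]\label{prop:fast}
Let
\[
\cG_R(t)=\sup_z\E_t\big[Y_R(\cE_R+\cE_R^{1/2}\cK_R)\big].
\]
Then, for $R\ge2$,
\[
y_R(t)\le C\cG_R(0)+CR^{-1/2}\cG_R(t)+C\int_0^tds\,\cG_R(s).
\]
\end{proposition}

Before proving the propositions, we show that they imply the theorem.

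\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let
\[
\Theta(t)=\sup_RR^k\big(y_R(t)+\pi_R(t)\big).
\]
For each fixed system, $\Theta$ is bounded on $[0,T]$. This follows from (\ref{eq:finite}) and from $\cE_R-1\le CR^{-7/8}N^2$. By (\ref{eq:equiv}), Assumption \ref{ass:omega} and Proposition \ref{prop:energy}, we have $\Theta(0)\le C_T$. We claim that
\begin{equation}\label{eq:GTheta}
\cG_R(t)\le C_TR^{-k}\Theta(t).
\end{equation}
Decomposing into momentum shells, and covering space by balls of radius $\min(P,R)$, we find
\[
\E_tY_R\le C\sum_P\min(P/R,R/P)^{k+1}y_P(t)\le CR^{-k}\Theta(t).
\]
By (\ref{eq:scales}), the event $\cE_R>C_1K_T(P/R)^3$ has probability at most $\pi_P(t)$, for $P\ge R$. Since $Y_R\le C\cE_R$, it follows that
\[
\E_t[Y_R\cE_R^2]\le(C_1K_T)^2\,\E_tY_R+C_T\sum_{P\ge R}(P/R)^9\pi_P(t)\le C_TR^{-k}\Theta(t).
\]
Next, $\cK_R\le C\cE_R+C\sum_{P\ge R}(P/R)^3Y_P$ and $Y_R\cE_R^{1/2}\le C(P/R)^6\cE_P^2$. Hence
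\[
Y_R(\cE_R+\cE_R^{1/2}\cK_R)\le C\sum_{P\ge R}(P/R)^9Y_P\cE_P^2,
\]
and (\ref{eq:GTheta}) follows.

Let $R_0\ge R_T$. For $R<R_0$ we use $\pi_R\le1$ and $y_R\le CR^5$, which follows from (\ref{eq:pauli}). For $R\ge R_0$ we use the two propositions and (\ref{eq:GTheta}). We obtain
\[
\Theta(t)\le C_TR_0^{k+5}+C_TR_0^{-1/2}\Theta(t)+C_T\int_0^tds\,\Theta(s).
\]
We fix $R_0$ so that $C_TR_0^{-1/2}\le1/2$. Gronwall's lemma gives $\Theta\le C_T$ on $[0,T]$. Summing over the momentum shells and using (\ref{eq:equiv}), we conclude that $M_j(\gamma_t^{(1)})\le C_T$ for $2j\le k-2$. Since $k$ is arbitrary, this is the claim for $\gamma_t^{(1)}$.

The bound just proved is uniform in $q$, and $M_j$ is lower semicontinuous with respect to the trace norm. To bound $M_j(\omega_t)$, it is thus enough to show that $\gamma_t^{(1)}\to\omega_t$ in trace norm as $q\to\infty$, with $\veps$ and $\omega$ fixed. Let $\Pi=\one(\lambda\cN\le\veps^3\tr\omega+1)$ and
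\[
d(t)=\sup_{A=A^*,\,\|A\|\le1}\jap{\Pi D_t(A)^2}_t^{1/2}.
\]
We apply (\ref{eq:evol}) to $A_s=U(s;t)AU(t;s)$, with the Fourier decomposition of $V$ into sines and cosines. On the range of $\Pi$ we have $\|\Gamma(B)\|\le C'\|B\|$, where $C'$ may depend on $\veps$ and $\omega$. We move the factors $D_s(g_y)$ to the right by (\ref{eq:pauli}), and we integrate in the Heisenberg picture. This gives
\[
d(t)\le d(0)+C'\int_0^tds\,(d(s)+\lambda).
\]
By (\ref{eq:var}), $d(0)^2\le C'\lambda$, so that $d(t)\to0$. The same identity with $A=1$ shows that the conserved quantity $\jap{(1-\Pi)(1+\lambda\cN)}_t$ tends to zero. Hence $\jap{D_t(A)}_t\to0$ uniformly in $\|A\|\le1$, as required.
\end{proof}

\subsection{Growth of the local energy}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Let $L=R^{1/16}$ and
\[
G(r)=\int_0^r\frac{s^L}{1+s^{L+3}}\,ds .
\]
Then $0\le G\le2$, $G(1/2)\le2^{-L}$, $G(2)\ge1/6$, and
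\begin{equation}\label{eq:G}
G'(r)\le\min(1,r^{-3}),\qquad|r^jG^{(j+1)}(r)|\le C_jL^jG'(r).
\end{equation}
We study the expectation of
\[
F=f(\cE),\qquad f(s)=G(s/K(t)),\qquad K(t)=K_0e^{c_0t}.
\]
Here $K_0$ is the constant of Lemma \ref{lem:initial}, so that $\E_0F\le C2^{-L}\le CR^{-k}$. The constant $c_0$ will be chosen below, independently of $T$. We set $K_T=2K(T)$ and we take $R_T\ge K_T^4$ large.

\paragraph{Removing one or two particles.} For $I=\{i\}$ or $I=\{i,j\}$, let $\cE^I$ be the energy of the configuration $Z^I$, and let $\theta_I=\sum_{l\in I}\theta_l$. We apply (\ref{eq:nbound}) to $Z^I$ and use $\bar\lambda Q^2\le R^{-7/8}$. As a function of $(\zeta_l)_{l\in I}$, we find
\[
\cE-\cE^I\in S(R^{-7/8}\theta_I\cE^I).
\]
Since $LR^{-7/8}=R^{-13/16}$, the chain rule and (\ref{eq:G}) give
\begin{equation}\label{eq:fprime}
f'(\cE)\asymp f'(\cE^I),\qquad f'(\cE)-f'(\cE^I)\in S\big(R^{-13/16}\theta_If'(\cE^I)\big).
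\end{equation}

We have to estimate $\frac i\veps[\cH,\Op^+(F)]$. In the commutators with $p_i^2/2$ and with $V_{ij}$ we write, respectively,
\begin{align*}
F&=\bar\lambda f'(\cE^i)e(\zeta_i)+\bar\lambda\lambda\sum_{j\ne i}f'(\cE^{ij})\tilde u(x_i,x_j)+r_i,\\
F&=\bar\lambda f'(\cE^{ij})\big(e(\zeta_i)+e(\zeta_j)\big)+r_{ij}.
\end{align*}
These equations define $r_i$ and $r_{ij}$. We obtain $\frac i\veps[\cH,\Op^+(F)]=\mathrm{I}+\mathrm{II}+\mathrm{III}$, where
\begin{align*}
\mathrm{I}&=\bar\lambda\sum_i\Op^+(f'(\cE^i))\otimes\frac i\veps\big[p_i^2/2,\Op^+(e)_i\big],\\
\mathrm{II}&=\bar\lambda\lambda\sum_{i\ne j}\Op^+(f'(\cE^{ij}))\otimes\frac i\veps\Big(\big[p_i^2/2,u(\hat x_i,\hat x_j)\big]+\big[V_{ij},\Op^+(e)_i\big]\Big),\\
\mathrm{III}&=\sum_i\frac i\veps\big[p_i^2/2,\Op^+(r_i)\big]+\lambda\sum_{i<j}\frac i\veps\big[V_{ij},\Op^+(r_{ij})\big].
\end{align*}

\paragraph{The terms $\mathrm{I}$ and $\mathrm{II}$.} By Lemma \ref{lem:calc}, the commutator in $\mathrm{I}$ has symbol in $S(w_i\jap{v_i}^3/R)$.

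In $\mathrm{II}$ there is a cancellation, which expresses the conservation of energy. Let $m_*(\zeta)=R^{-1}w(x)\jap{v}\jap{v/R}^{16}$. The function $\nabla\tau-v\in S(\jap{v})$ vanishes for $|v|\le Q$, and $Q^{16}=R^{17}$. Hence $\nabla_ve-wv\in S(m_*)$. Since $W$ is even, also
\[
(wv)*W-wv=\int dx'dv'\,\big(w(x-x')-w(x)\big)(v-v')W(x',v')\in S(m_*).
\]
Thus $\nabla_v(e*W-wv^2/2)\in S(m_*)$. By Lemma \ref{lem:calc}(iii), the symbol of $\frac i\veps[V_{ij},\Op^+(e)_i]$ is $-w_iv_i\cdot\nabla V(x_i-x_j)$ modulo $S(\kappa_{ij}m_*(\zeta_i))$. On the other hand, $\theta_j-\theta_i\in S(R^{-1}\theta_i\jap{x_i-x_j}^5)$. Therefore $v_i\cdot\nabla_{x_i}u$ equals $w_iv_i\cdot\nabla V(x_i-x_j)$ modulo the same class. The two-particle operator in $\mathrm{II}$ thus has symbol in $S(\kappa_{ij}m_*(\zeta_i))$.

\paragraph{The term $\mathrm{III}$.} We compute
\begin{align*}
\nabla_{x_i}r_i&=\bar\lambda\big(f'(\cE)-f'(\cE^i)\big)\nabla_xe(\zeta_i)+\bar\lambda\lambda\sum_{j\ne i}\big(f'(\cE)-f'(\cE^{ij})\big)\nabla_{x_i}\tilde u(x_i,x_j),\\
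\nabla_{v_i}r_{ij}&=\bar\lambda\big(f'(\cE)-f'(\cE^{ij})\big)w_i\nabla\tau(v_i).
\end{align*}
By (\ref{eq:fprime}) and the decay of $V$, as functions of $\zeta_i$ and of $(\zeta_i,\zeta_j)$ respectively,
\begin{align*}
\nabla_{x_i}r_i&\in S\Big(\bar\lambda R^{-13/16}f'(\cE^i)\,\theta_iw_i\Big(\frac{\jap{v_i}^2}{R}+\lambda\sum_{j\ne i}\kappa_{ij}\Big)\Big),\\
\nabla_{v_i}r_{ij}&\in S\big(\bar\lambda R^{-13/16}f'(\cE^{ij})(\theta_i+\theta_j)w_i\jap{v_i}\big),
\end{align*}
and similarly for $\nabla_{v_j}r_{ij}$. By Lemma \ref{lem:calc}(i) and (iii), these are the only derivatives needed to estimate the commutators in $\mathrm{III}$. In the second sum of $\mathrm{III}$, we use $(\theta_i+\theta_j)\jap{x_i-x_j}^{-14}\le C\theta_i\kappa_{ij}$.

\paragraph{Conclusion.} We apply (\ref{eq:cond}) to all terms and use $f'(\cE^I)\asymp f'(\cE)$. Since $\partial_tF=-c_0\cE f'(\cE)$, we get
\begin{equation}\label{eq:dF}
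\frac d{dt}\E_tF\le\E_t\Big[f'(\cE)\Big(-c_0\cE+C\bar\lambda\sum_iw_i\jap{v_i}\Big(\frac{\jap{v_i}^2}R+\frac{n_i\jap{v_i/R}^{16}}R+\frac{\theta_in_i}{R^{13/16}}\Big)\Big)\Big],
\end{equation}
with $C$ independent of $c_0$ and $T$.

Consider the particles with $\jap{v_i}<R$. By (\ref{eq:coercive}), the first two terms in the sum contribute at most $C\cE$. For the third, the Cauchy--Schwarz inequality and (\ref{eq:nbound}) give the bound
\[
CR^{-13/16}\cE^{1/2}\Big(\bar\lambda\sum_iw_in_i\cdot\theta_in_i\Big)^{1/2}\le CR^{-1/16}\cE^{5/4}.
\]
With $r=\cE/K(t)$, and since $R\ge K(t)^4$, we have
\[
R^{-1/16}\cE^{5/4}f'(\cE)\le r^{5/4}G'(r)\le2\cE f'(\cE)+6F,
\]
where we distinguished $r\le2$ and $r>2$. We now fix $c_0$ so large that all multiples of $\cE f'(\cE)$ are absorbed.

For a particle with $\jap{v_i}\ge R$, the summand in (\ref{eq:dF}) is at most $C\cE^{1/2}\theta_iR^2(\jap{v_i}/R)^{17}$, by (\ref{eq:nbound}). Moreover, $\cE^{1/2}f'(\cE)\le1$. Decomposing into momentum shells, we arrive at
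\[
\frac d{dt}\E_tF\le C\,\E_tF+C\sum_{P\ge R}(P/R)^{18}y_P(t).
\]
The claim follows from Gronwall's lemma, because $F\ge1/6$ when $\cE>K_T$.
\end{proof}

\subsection{Growth of the number of fast particles}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
Let $\chi,\tilde\chi\in C_c^\infty((0,\infty))$ be non-negative, with $\chi=1$ on $[3/8,2]$ and $\tilde\chi=1$ on the support of $\chi$. Below, $\chi$, $\chi'$ and $\tilde\chi$ are always evaluated at $v_1^2/(2R^2)$. Let
\[
g(v)=\sqrt{R+v^2}-\sqrt R .
\]
Then
\begin{equation}\label{eq:g}
|v|\le g(v)+\sqrt R,\qquad g\in S(\jap{v})\cap S(R^{-1/2}\jap{v}^2),\qquad\nabla g\in S(1).
\end{equation}
We introduce the symbols
\[
a_1=w_1^3\chi,\qquad a_2=R^{-2}w_1^3\chi'\,V(x_1-x_2),\qquad a_3=R^{-4}w_1^2\tilde\chi\,\frac{v_1\cdot(x_2-x_1)}{\jap{x_2-x_1}}\,w_2\,g(v_2).
\]
The symbol $a_1$ counts fast particles. The symbol $a_2$ adds, to first order, the potential energy to the argument of $\chi$. The symbol $a_3$ is a Morawetz functional. With a large constant $B_1$, we set
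\[
\mathcal{L}=\frac\lambda R\sum_i\Op(a_1)_i+\frac{\lambda^2}R\sum_{i\ne j}\Op(a_2+B_1a_3)_{ij}.
\]

\paragraph{Admissible symbols.} Consider the order functions
\begin{align*}
m^{(1)}&=w_1\sigma_1,\\
m^{(2)}&=w_1\sigma_1\big(R^{-3/2}w_1\kappa_{12}+R^{-2}w_2\jap{x_1-x_2}^{-1}+R^{-3}w_2\jap{v_2}^2\big),\\
m^{(3)}&=w_1\sigma_1\big(R^{-3}w_1\kappa_{12}\kappa_{13}+R^{-9/2}w_1\kappa_{13}\,w_2\jap{v_2}^2+R^{-3}w_2\kappa_{23}\big).
\end{align*}
By Lemma \ref{lem:coercive}, for $r=1,2,3$,
\begin{equation}\label{eq:adm}
\frac{\lambda^r}R\sum_{i_1,\dots,i_r}m^{(r)}(\zeta_{i_1},\dots,\zeta_{i_r})\le CY_R(\cE+\cE^{1/2}\cK),
\end{equation}
where coinciding indices are allowed. We call an $r$-particle symbol admissible if it lies in $S(m^{(r)})$. By (\ref{eq:cond}) and (\ref{eq:adm}), the corresponding $r$-body operator with prefactor $\lambda^r/R$ has expectation bounded by $C\cG_R(t)$.

By (\ref{eq:g}), the symbols $R^{1/2}a_2$ and $R^{1/2}a_3$ are admissible. Since $\nabla a_1\in S(m^{(1)}/R)$, so is $R(a_1*W-a_1)$. Therefore
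\begin{equation}\label{eq:Lcomp}
\Big|\jap{\mathcal{L}}_t-\frac\lambda R\,\E_t\sum_ia_1(\zeta_i)\Big|\le CR^{-1/2}\cG_R(t).
\end{equation}
Now $0\le a_1\le Cm^{(1)}$, and $a_1$ is bounded below by a positive constant on the set that defines $y_R$. Hence the proposition follows from (\ref{eq:Lcomp}) once we show that
\begin{equation}\label{eq:dL}
\frac d{dt}\jap{\mathcal{L}}_t\le C\cG_R(t).
\end{equation}
We sort the terms of $\frac i\veps[\cH,\mathcal{L}]$ by their power of $\lambda$, and we use Lemma \ref{lem:calc}(iii).

\paragraph{Terms of order $\lambda$ and $\lambda^3$.} The term of order $\lambda$ has symbol $v_1\cdot\nabla_xa_1$, which is admissible. The terms of order $\lambda^3$ are the commutators of $\Op(a_2+B_1a_3)_{ij}$ with $V_{il}$, $V_{jl}$ and $V_{ij}$. By (\ref{eq:g}),
\begin{gather*}
\nabla_{v_1}a_2\in S(R^{-3}w_1^3\sigma_1\kappa_{12}),\qquad\nabla_{v_2}a_2=0,\\
\nabla_{v_1}a_3\in S(R^{-9/2}w_1^2\sigma_1w_2\jap{v_2}^2),\qquad\nabla_{v_2}a_3\in S(R^{-3}w_1^2\sigma_1w_2).
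\end{gather*}
Hence the commutators with $V_{13}$ and $V_{23}$ have admissible symbols. The commutator with $V_{12}$ has symbol in $S(m^{(3)}(\zeta_1,\zeta_2,\zeta_2)+m^{(3)}(\zeta_1,\zeta_2,\zeta_1))$, so it is also covered by (\ref{eq:adm}).

\paragraph{Terms of order $\lambda^2$.} These come from $[V_{12},\Op(a_1)]$ and from the commutators of $\Op(a_2)$ and $\Op(a_3)$ with the kinetic energy. Let $\mathsf{H}$ be the Hessian of $\jap{\cdot}$ at $x_2-x_1$. It satisfies $\mathsf{H}\ge\jap{x_1-x_2}^{-3}$ and $\mathsf{H}\in S(\jap{x_1-x_2}^{-1})$. Modulo admissible symbols, the three contributions are
\begin{align*}
\text{from }a_1:\quad&-R^{-2}w_1^3\chi'\,v_1\cdot\nabla V(x_1-x_2),\\
\text{from }a_2:\quad&\phantom{-}\;R^{-2}w_1^3\chi'\,(v_1-v_2)\cdot\nabla V(x_1-x_2),\\
\text{from }a_3:\quad&-R^{-4}w_1^2\tilde\chi\,(v_1\cdot\mathsf{H}v_1)\,w_2\,g(v_2).
\end{align*}
Indeed, the terms omitted in the first two lines lie in $S(R^{-2}w_1^3\sigma_1\kappa_{12})$. In the third line we omitted the term with $v_1\cdot\mathsf{H}v_2$ and the terms where the derivative falls on a weight. They lie in $S(R^{-3}w_1^2\sigma_1w_2\jap{v_2}^2)$.

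The terms with $v_1\cdot\nabla V$ cancel. After subtracting one more admissible symbol, we are left with
\[
b=-R^{-2}w_1^3\chi'\,v_2\cdot\nabla V(x_1-x_2)-B_1\tilde\chi\Big(R^{-4}w_1^2\,(v_1\cdot\mathsf{H}v_1)\,w_2\,g(v_2)+R^{-3/2}w_1^3\kappa_{12}\Big).
\]
On the support of $\chi'$ we have $\tilde\chi=1$ and $|v_1|\asymp R$. Moreover, $w_1|\nabla V(x_1-x_2)|\le Cw_2\jap{x_1-x_2}^{-3}$. The first inequality in (\ref{eq:g}) thus shows that $b\le0$, if $B_1$ is large enough.

It remains to pass from $b\le0$ to an operator inequality. On $\R^{12}$, let
\[
\mathcal{D}=\frac\veps4\big(R^{-1/2}\Delta_x+R^{1/2}\Delta_v\big).
\]
The operator $e^{\mathcal{D}}$ is the convolution with the Wigner function of a Gaussian pure state. Hence $\Op(e^{\mathcal{D}}b)\le0$. The symbol $b$ is supported where $|v_1|\asymp R$, and
\[
|\partial_x^\alpha\partial_v^\beta b|\le C_{\alpha\beta}R^{-2-|\beta|/2}\,w_1^2w_2\jap{x_1-x_2}^{-1}(R+v_2^2)^{1/2}.
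\]
For $0\le s\le1$, the Gaussian kernel of $e^{s\mathcal{D}}$ has width at most $1$ in $x$ and at most $R^{1/4}$ in $v$. Also, $|v_1-v'|\asymp R$ implies $1\le C\sigma_1\jap{v'/R^{1/4}}^{2k+6}$. It follows that
\[
e^{\mathcal{D}}b-b=\int_0^1ds\,e^{s\mathcal{D}}\mathcal{D}b\in S\big(R^{-5/2}w_1^2\sigma_1w_2\jap{x_1-x_2}^{-1}(R+v_2^2)^{1/2}\big).
\]
This symbol is admissible, because $(R+v_2^2)^{1/2}\le R^{1/2}+R^{-1/2}v_2^2$. We have proved (\ref{eq:dL}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

\subsection{Fluctuations in phase space cells}

In this section constants may depend on $T$ and $\delta$. We can assume $\delta\le1/3$. We set
\[
\eta=\veps^{3/2},\qquad R=\veps^{-\delta/16},
\]
and we fix an even integer $k\ge8+48/\delta$. Then
\begin{equation}\label{eq:param}
R^{4-k/2}\le\eta,\qquad\sqrt\veps\le R^{-24}.
\end{equation}
We choose $\ell$ large, depending on $k$. Some symbols below have only finitely many derivatives, but their number grows with $\ell$. This suffices, by the last sentence of Lemma \ref{lem:calc}.

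For $c=(y,\xi)\in\R^6$, let
\[
\phi_y(x)=\phi(x-y),\qquad a_c(\zeta)=\phi(x-y)\phi(v-\xi),\qquad A_c=\Op(a_c),\qquad m_c(\zeta)=\jap{\zeta-c}^{-k-16}.
\]
With $\widetilde V=(1-\Delta)^\ell V\in\mathcal{S}(\R^3)$ and $\widetilde V_y=\widetilde V(\cdot-y)$, we have
\begin{equation}\label{eq:factor}
V(x-x')=\int dy\,\widetilde V_y(x)\phi_y(x').
\end{equation}
We will always use (\ref{eq:evol}) with this decomposition.

Theorem \ref{thm:moments} has the following consequences.

\begin{lemma}\label{lem:apriori}
Let $A=\Op(a)$, with $a\in S(m_c)$ real. Then $\|D_t(A)\|\le C$, and
\[
\veps^3|\tr A\omega_t|\le C\jap{\xi}^{-k},\qquad\jap{D_t(A)^2}_t\le C\jap{\xi}^{-k},\qquad\jap{D_0(A)^2}_0\le C\eta^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calc}(ii), $A$ is the difference of two operators $B$ with $0\le B\le C\Op^+(m_c)$. They satisfy $\|\Gamma(B)\|\le\veps^3\tr B\le C$, and so $\Gamma(B)^2\le C\Gamma(B)$. Since $m_c\le C\jap{\xi}^{-k}\jap{x-y}^{-4}\jap{v}^k$, Theorem \ref{thm:moments} and (\ref{eq:equiv}) give $\veps^3\tr B(\gamma_t^{(1)}+\omega_t)\le C\jap{\xi}^{-k}$. This proves the first three bounds. The last follows from (\ref{eq:var}) and $\|A\|_{\mathrm{HS}}^2\le C\veps^{-3}$.
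\end{proof}

In particular, by (\ref{eq:param}), cells with large momentum are negligible:
\begin{equation}\label{eq:tail}
\int_{|\xi|>R}d\xi\,\jap{\xi}\,\jap{D_t(A_{(y,\xi)})^2}_t^{1/2}\le C\eta .
\end{equation}
The quantity we want to control is
\[
\cA_t(y)=\int_{|\xi|\le R}d\xi\,\big\langle|D_t(A_{(y,\xi)})|\big\rangle_t .
\]
The fluctuation fields do not commute, but their commutators are of order $\veps^4\le\eta^2$. The next lemma allows us to treat them as commuting variables on the scale $\eta$. We will apply it in each sector.

\begin{lemma}\label{lem:comm}
Let $G$ and $X=X^*$ be bounded operators. In every state,
\[
|\jap{GX}|\le\big(\|G\|+\eta^{-1}\|[G,X]\|\big)\big(\jap{|X|}+\eta\big).
\]
\end{lemma}

\begin{proof}
Let $X_\eta=|X+i\eta|$. Commuting $G$ with $X+i\eta$, we see that $X_\eta GX_\eta^{-1}$ and $X_\eta^{-1}GX_\eta$ have norm at most $\|G\|+\eta^{-1}\|[G,X]\|$. By interpolation, so does $X_\eta^{-1/2}GX_\eta^{1/2}$. Now write
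\[
GX=X_\eta^{1/2}\big(X_\eta^{-1/2}GX_\eta^{1/2}\big)\big(XX_\eta^{-1}\big)X_\eta^{1/2},
\]
and use $\|XX_\eta^{-1}\|\le1$ and $X_\eta\le|X|+\eta$.
\end{proof}

\begin{lemma}\label{lem:super}
With $\cO_z$ as in Theorem \ref{thm:main}, we have
\[
\big\langle|D_t(\phi_y)|\big\rangle_t\le C\cA_t(y)+CR^3\eta,\qquad
\big\langle|D_t(\cO_z)|\big\rangle_t\le C\int dy\,\jap{y-z}^{-4}\cA_t(y)+CR^3\eta .
\]
\end{lemma}

\begin{proof}
Let $X$ be $D_t(\phi_y)$ or $D_t(\cO_z)$, and let $\Sigma=\frac2\pi\arctan(X/\eta)$. Then $\|\Sigma\|\le1$ and $|X|\le\Sigma X+\eta$. The commutator of $A_c$ with $\phi_y$ or $\cO_z$ has symbol in $S(\veps m_c)$. By (\ref{eq:pauli}) and Lemma \ref{lem:calc}(ii), $\|[X,D_t(A_c)]\|\le C\veps^4$ for every $c$. The derivative of $\arctan$ has an integrable Fourier transform, so that $\|[\Sigma,D_t(A_c)]\|\le C\veps^4/\eta\le C\eta$. We use Lemma \ref{lem:comm} for $|\xi|\le R$, and (\ref{eq:tail}) for $|\xi|>R$. For every $y'\in\R^3$, we find
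\[
\int d\xi\,\big|\jap{\Sigma D_t(A_{(y',\xi)})}_t\big|\le C\cA_t(y')+CR^3\eta .
\]
The claims follow from the strongly convergent representations
\[
\phi_y=\int d\xi\,A_{(y,\xi)},\qquad\cO_z=\int dy'd\xi\,\widetilde{\cO}(y'-z,\xi)A_{(y',\xi)},
\]
where $\widetilde{\cO}=(1-\Delta_x)^\ell(1-\Delta_v)^\ell\cO$ satisfies $|\widetilde{\cO}(x,v)|\le C\jap{x}^{-4}$.
\end{proof}

The central step is a linear estimate for the negative part of the fluctuations. We write $X_-=\max(-X,0)$.

\begin{proposition}[Growth of the Deficit]\label{prop:deficit}
For $c=(y,\xi)$ with $|\xi|\le R$,
\[
\big\langle D_t(A_c)_-\big\rangle_t\le C\eta+C\jap{\xi}^{-4}\int_0^tds\int dy'\,\jap{y-y'}^{-8}\big\langle|D_s(\phi_{y'})|\big\rangle_s .
\]
\end{proposition}

We prove this in Section \ref{sec:deficit}. First, we use it to obtain the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta$ be as in (\ref{eq:theta}), with the present value of $R$, and let
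\[
\mathcal{I}(t)=\int dy\,\theta(y)\cA_t(y).
\]
By Lemma \ref{lem:apriori}, $\mathcal{I}$ is bounded on $[0,T]$. We insert $|X|=X+2X_-$ in the definition of $\cA_t$.

By (\ref{eq:tail}), the contribution of $X$ to $\mathcal{I}(t)$ is $\jap{D_t(\theta*\phi)}_t+O(R^3\eta)$. The function $\theta*\phi$ commutes with all potentials, and $\int d\xi\,\xi\,\phi(v-\xi)=v$. Hence
\[
\frac d{dt}\jap{D_t(\theta*\phi)}_t=\big\langle D_t\big(\Op(v\cdot\nabla\theta*\phi)\big)\big\rangle_t=\int dy\,d\xi\;\xi\cdot\nabla\theta(y)\,\jap{D_t(A_{(y,\xi)})}_t .
\]
Since $|\nabla\theta|\le C\theta/R$, the right-hand side is at most $C\mathcal{I}(t)+CR^2\eta$. At time zero, $\jap{D_0(\theta*\phi)}_0=0$.

For the contribution of $X_-$ we use Proposition \ref{prop:deficit}, Lemma \ref{lem:super}, the integrability of $\jap{\xi}^{-4}$ and the bound $\theta*\jap{\cdot}^{-8}\le C\theta$. Altogether,
\[
\mathcal{I}(t)\le CR^6\eta+C\int_0^tds\,\mathcal{I}(s).
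\]
Gronwall's lemma gives $\mathcal{I}(t)\le CR^6\eta$. Since $\jap{y-z}^{-4}\le\theta(y)$, Lemma \ref{lem:super} yields
\begin{equation}\label{eq:LLN}
\big\langle|D_t(\cO_z)|\big\rangle_t+\int dy\,\jap{y-z}^{-4}\big\langle|D_t(\phi_y)|\big\rangle_t\le CR^6\eta .
\end{equation}
Multiplying by $\veps^{-3}$, we obtain (\ref{eq:main2}).

We turn to (\ref{eq:main1}). Let $J=\vartheta(p/R)\W_z$, where $\vartheta\in C_c^\infty(\R^3)$ is real and equals one on the unit ball. The operator $(\W_z-J)^*(\W_z-J)$ has symbol in $S(R^{-k}\jap{x-z}^{-4}\jap{v}^k)$. By Theorem \ref{thm:moments} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cut}
\veps^3\|\W_z\gamma\W_z-J\gamma J^*\|_{\tr}\le CR^{-k/2}\le C\eta\qquad\text{for }\gamma=\gamma_t^{(1)},\ \omega_t .
\end{equation}
For $|\alpha|+|\beta|\le4$, the operator $(\hat x-z)^\alpha p^\beta J^*$ has symbol in $S(R^4\jap{x-z}^{-4}\jap{v/R}^{-4})$. Its trace norm is thus at most $C\veps^{-3}R^7$. By Theorem \ref{thm:moments},
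\begin{equation}\label{eq:mf}
\|\partial^\alpha(\veps^3V*\varrho_s)\|_\infty\le C_\alpha\qquad\text{for all }\alpha\text{ and }s\le T.
\end{equation}
Hence $\frac i\veps[h_s,(\hat x-z)^\alpha p^\beta]$ is a combination of monomials of degree at most four, multiplied on the left by bounded functions. Gronwall's lemma gives
\begin{equation}\label{eq:spread}
\veps^3\big\|\jap{\hat x-z}^4U(s;t)J^*\big\|_{\tr}\le CR^7 .
\end{equation}

Now let $A=A^*$ with $\|A\|\le1$, and set $A_s=U(s;t)J^*AJU(t;s)$ and $B_{s,y}=\Gamma(\frac i\veps[\widetilde V_y,A_s])$. By (\ref{eq:pauli}) and (\ref{eq:spread}),
\[
\|B_{s,y}\|+\lambda^{-1}\|[B_{s,y},D_s(\phi_y)]\|\le C\veps^{-1}R^7\jap{y-z}^{-4}.
\]
From (\ref{eq:evol}), Lemma \ref{lem:comm} and (\ref{eq:LLN}), we conclude that
\[
\veps^3\big|\tr AJ(\gamma_t^{(1)}-\omega_t)J^*\big|\le\int_0^tds\int dy\,\big|\jap{B_{s,y}D_s(\phi_y)}_s\big|\le C\veps^{-1}R^{13}\eta\le C\veps^{\frac12-\delta}.
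\]
Taking the supremum over $A$ and using (\ref{eq:cut}), we obtain (\ref{eq:main1}).
\end{proof}

\subsection{Growth of the deficit}\label{sec:deficit}

\begin{proof}[Proof of Proposition \ref{prop:deficit}]
We transport the cell backwards in time. Let $\Phi_{t,s}$ be the classical flow of $v^2/2+\veps^3V*\varrho_s(x)$, from time $s$ to time $t$. By (\ref{eq:mf}), all derivatives of positive order of $\Phi_{t,s}$ and of its inverse are bounded. Let
\[
a_s=a_c\circ\Phi_{t,s},\qquad c_s=(y_s,\xi_s)=\Phi_{s,t}(c),\qquad X_s=D_s(\Op(a_s)).
\]
Then $|\xi_s-\xi|\le C$ and $|y_s-y|\le C\jap{\xi}$. By (\ref{eq:phi}),
\begin{equation}\label{eq:loglip}
|\partial^\alpha a_s|\le Ca_s\le Cm_{c_s}\qquad\text{for }|\alpha|\le\ell .
\end{equation}
The symbol $a_s$ solves the Liouville equation. By Lemma \ref{lem:calc}(iii), the operator $\partial_s\Op(a_s)+\frac i\veps[h_s,\Op(a_s)]$ therefore has symbol in $S(\veps^2m_{c_s})$. Thus (\ref{eq:evol}) reads
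\begin{equation}\label{eq:Xdot}
\dot X_s:=\partial_sX_s+\frac i\veps[\cH,X_s]=\int dy'\,\mathrm{Re}\,(B_{y'}D_{y'})+O(\veps^2),
\end{equation}
with an error in operator norm. Here we abbreviate
\[
B_{y'}=\Gamma\Big(\frac i\veps[\widetilde V_{y'},\Op(a_s)]\Big),\qquad D_{y'}=D_s(\phi_{y'}),\qquad\varpi=\jap{y'-y_s}^{-16}.
\]
The order function $\jap{x-y'}^{-16}m_{c_s}$ has integral at most $C\varpi$. Lemma \ref{lem:calc} and (\ref{eq:pauli}) give
\begin{equation}\label{eq:BD}
\|B_{y'}\|\le C\varpi,\qquad\|[X_s,B_{y'}]\|+\|[D_{y'},B_{y'}]\|\le C\veps^3\varpi,\qquad\|[X_s,D_{y'}]\|\le C\veps^4 .
\end{equation}

\paragraph{The size of $B_{y'}$ when there is a deficit.} Let $\Pi=\one(X_s\le\eta)$. We claim that
\begin{equation}\label{eq:PiB}
\|\Pi B_{y'}\|\le C\varpi^{1/2}\jap{\xi}^{-12}.
\end{equation}
By Lemma \ref{lem:calc}, $\Gamma(\Op^+(a_s))=X_s+\veps^3\tr\Op(a_s)\omega_s+O(\sqrt\veps)$. Lemma \ref{lem:apriori}, (\ref{eq:param}) and $|\xi|\le R$ give
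\[
\Pi\,\Gamma(\Op^+(a_s))\,\Pi\le\eta+C\jap{\xi}^{-k}+C\sqrt\veps\le C\jap{\xi}^{-24}.
\]
In the same way, $B_{y'}=\Gamma(\Op^+(b))+O(\sqrt\veps\,\varpi)$, where $b=-\nabla\widetilde V_{y'}\cdot\nabla_va_s$. By (\ref{eq:loglip}), the positive and negative parts of $b$ satisfy $b_\pm\le Ca_s$ and $\int b_\pm\le C\varpi$. Hence the non-negative operators $B_\pm=\Gamma(\Op^+(b_\pm))$ obey
\[
\|\Pi B_\pm\|^2\le\|B_\pm\|\,\|\Pi B_\pm\Pi\|\le C\varpi\jap{\xi}^{-24}.
\]
This proves (\ref{eq:PiB}).

\paragraph{Differentiating the negative part.} By Lemma \ref{lem:apriori}, the spectrum of $X_s$ lies in a fixed bounded interval. We multiply $x_-$ by a smooth cutoff that equals one on a unit neighbourhood of this interval, and we convolve with an even mollifier supported in $[-\eta,\eta]$. The resulting function $g$ satisfies $|\hat g(\tau)|\le C\jap{\tau}^{-2}\jap{\eta\tau}^{-2}$, so that
\[
\int d\tau\,|\tau||\hat g(\tau)|\le C(1+|\log\eta|)\le C\veps^{-1/2},\qquad\int d\tau\,\tau^2|\hat g(\tau)|\le C\eta^{-1}.
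\]
On the spectrum of $X_s$ we have $x_-\le g(x)\le x_-+\eta$ and $|g'(x)|\le\one(x\le\eta)$.

Writing $g(x)=\int d\tau\,\hat g(\tau)e^{i\tau x}$, Duhamel's formula gives
\[
\frac d{ds}\jap{g(X_s)}_s=\jap{\cT(\dot X_s)}_s,\qquad\cT(Y)=\int d\tau\,i\tau\hat g(\tau)\int_0^1dr\,e^{ir\tau X_s}Ye^{i(1-r)\tau X_s}.
\]
The linear map $\cT$ commutes with taking adjoints, and $\|\cT(Y)\|\le C\veps^{-1/2}\|Y\|$. In particular, the error in (\ref{eq:Xdot}) contributes at most $C\eta$. Next, we use $\|[e^{i\tau X_s},Y]\|\le|\tau|\,\|[X_s,Y]\|$ to commute $B_{y'}$ and $D_{y'}$ through the exponentials. With (\ref{eq:BD}), we find
\begin{align*}
\|\cT(B_{y'}D_{y'})-\cT(B_{y'})D_{y'}\|&\le C\eta^{-1}\veps^4\varpi=C\veps\eta\varpi,\\
\|\cT(B_{y'})-g'(X_s)B_{y'}\|&\le C\eta^{-1}\veps^3\varpi\le C\veps\varpi,\\
\|[\cT(B_{y'}),D_{y'}]\|&\le C(\veps^{-1/2}\veps^3+\eta^{-1}\veps^4)\varpi\le C\veps\eta\varpi .
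\end{align*}
Moreover, $\|g'(X_s)B_{y'}\|\le\|\Pi B_{y'}\|$. We apply Lemma \ref{lem:comm} with $G=\cT(B_{y'})$, and we use (\ref{eq:PiB}) and $\veps\le C\jap{\xi}^{-12}$. This gives
\[
\big|\jap{\cT(B_{y'}D_{y'})}_s\big|\le C\varpi^{1/2}\jap{\xi}^{-12}\big(\jap{|D_{y'}|}_s+\eta\big).
\]
Since $\varpi^{1/2}\le C\jap{\xi}^8\jap{y-y'}^{-8}$, we conclude that
\[
\frac d{ds}\jap{g(X_s)}_s\le C\eta+C\jap{\xi}^{-4}\int dy'\,\jap{y-y'}^{-8}\jap{|D_{y'}|}_s .
\]
Finally, $X_t=D_t(A_c)$, and $\jap{g(X_0)}_0\le C\eta$ by Lemma \ref{lem:apriori}. Integration over $s\in[0,t]$ completes the proof.
\end{proof}

\appendix

\section{Bound on the initial local energy}\label{app:initial}

We use the notation of Section \ref{sec:moments}.

\begin{lemma}\label{lem:initial}
There are constants $K_0\ge1$ and $C$ such that, for all $R$ and $z$,
\[
\PP_0(\cE_R>K_0/2)\le C2^{-L},\qquad L=R^{1/16}.
\]
\end{lemma}

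\begin{proof}
We can assume that $R$ is large. Let
\[
w_\square=\sup_\square w,\qquad e_\square=\lambda\sum_{x_i\in\square}\min(\jap{v_i},Q)^2,\qquad n_\square=\lambda\,\#\{i:x_i\in\square\}.
\]
By the proof of Lemma \ref{lem:coercive},
\[
\cE-1\le C\sum_\square X_\square,\qquad X_\square=R^{-3}w_\square(e_\square+n_\square^2).
\]
By Wick's theorem, the correlation functions of $\PP_0$ are sums over the spins of determinants of non-negative matrices. By Hadamard's inequality, they are bounded by the products of the intensity $q(2\pi\veps)^{-3}\jap{\psi_\zeta,\omega\psi_\zeta}$. Hence the moments of $\sum_\square X_\square$ are bounded by those for the Poisson process with this intensity. We denote the Poisson expectation by $\E'$.

Assumption \ref{ass:omega} and (\ref{eq:equiv}) give $\E'n_\square\le\E'e_\square\le C$. Since $\lambda\le1$, the exponential formula for Poisson processes yields $\E'\exp(n_\square)\le C$ and $\E'\exp(e_\square/Q^2)\le1+C/Q^2$. Using $\sum_\square w_\square\le CR^3$ and $R^{-3}Q^2=R^{-7/8}$, we obtain
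\[
\sum_\square\E'X_\square^r\le(Cr)^{2r}R^{-7(r-1)/8}\qquad\text{for all integers }r\ge1 .
\]
Under $\E'$ the variables $X_\square$ are independent. We expand the $j$-th power of their sum, and we group equal cubes. There are at most $j^{2l}$ partitions of $j$ elements into $j-l$ blocks, and $r^{2r}\le j^{4(r-1)}$ for $1\le r\le j$. Therefore
\[
\E'\Big(\sum_\square X_\square\Big)^j\le C^j\sum_{l\ge0}\big(j^6R^{-7/8}\big)^l .
\]
For $j=\lceil L\rceil$ and $R$ large, this is at most $2C^j$. The claim follows from Markov's inequality.
\end{proof}

\section{Proof of Proposition \ref{prop:trap}}\label{app:trap}

Since $V_{\mathrm{ext}}\ge0$ has bounded second derivatives, $|\nabla V_{\mathrm{ext}}|^2\le CV_{\mathrm{ext}}$. Fix $z\in\R^3$, and let $E=1+V_{\mathrm{ext}}(z)$ and $h=\veps/\sqrt E\le1$. On $B_2(z)$, the function $(1+V_{\mathrm{ext}})/E$ is bounded above and below by positive constants, and all its derivatives are bounded. Thus
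\[
\frac{H+1}E=-\frac{h^2}2\Delta+\frac{1+V_{\mathrm{ext}}}E
\]
is semiclassically elliptic on $B_2(z)$, uniformly in $z$. The parametrix construction for elliptic semiclassical operators \cite[Chapters 4 and 7]{Zw} gives, for every $j\in\N$, the interior estimate
\[
\sum_{|\alpha|\le2j}\|(h\nabla)^\alpha\psi\|_{L^2(B_1(z))}\le CE^{-j}\|(H+1)^j\psi\|_{L^2(B_2(z))}+Ch^{2j}\|\psi\|_{L^2(B_2(z))}.
\]
Multiplying by $E^j$, we find
\[
\sum_{|\alpha|\le2j}\|p^\alpha\psi\|_{L^2(B_1(z))}\le C\|(H+1)^j\psi\|_{L^2(B_2(z))}+C\|\psi\|_{L^2(B_2(z))}.
\]
In both cases of the proposition, $\omega$ is a function of $H$ with $\omega\le e^{\beta_0(\mu-H)}$. Hence $(H+1)^{2j}\omega\le Ce^{-\beta_0H/2}$. Applying the last estimate to $\omega^{1/2}\psi$, with $\psi$ running over an orthonormal basis, we obtain
\[
\sum_{|\alpha|\le2j}\big\|\one_{B_1(z)}p^\alpha\omega^{1/2}\big\|_{\mathrm{HS}}^2\le C\int_{B_2(z)}dx\,e^{-\beta_0H/2}(x;x).
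\]
By the Feynman--Kac formula and $V_{\mathrm{ext}}\ge0$, the integrand is at most $(\pi\beta_0\veps^2)^{-3/2}$. This proves that $M_{2j}(\omega)\le C$. Finally, $\tr e^{-\beta_0H/2}<\infty$ by the Golden--Thompson inequality. Integrating the last display over $z$ thus shows that $\|p^\alpha\omega^{1/2}\|_{\mathrm{HS}}<\infty$ for all $\alpha$. \qed

\begin{thebibliography}{99}

\bibitem{BJPSS} N.~Benedikter, V.~Jak\v{s}i\'c, M.~Porta, C.~Saffirio and B.~Schlein. Mean-field evolution of fermionic mixed states. \emph{Comm. Pure Appl. Math.} \textbf{69}, 2250--2303 (2016).

\bibitem{BPS} N.~Benedikter, M.~Porta and B.~Schlein. Mean-field evolution of fermionic systems. \emph{Comm. Math. Phys.} \textbf{331}, 1087--1131 (2014).

\bibitem{CCMP} E.~Caglioti, S.~Caprino, C.~Marchioro and M.~Pulvirenti. The Vlasov equation with infinite mass. \emph{Arch. Ration. Mech. Anal.} \textbf{159}, 85--108 (2001).

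\bibitem{CMP} E.~Caglioti, C.~Marchioro and M.~Pulvirenti. Non-equilibrium dynamics of three-dimensional infinite particle systems. \emph{Comm. Math. Phys.} \textbf{215}, 25--43 (2000).

\bibitem{CMS} G.~Cavallaro, C.~Marchioro and C.~Spitoni. Dynamics of infinitely many particles mutually interacting in three dimensions via a bounded superstable long-range potential. \emph{J. Stat. Phys.} \textbf{120}, 367--417 (2005).

\bibitem{CLL} L.~Chen, J.~Lee and M.~Liew. Combined mean-field and semiclassical limits of large fermionic systems. \emph{J. Stat. Phys.} \textbf{182} (2021).

\bibitem{CLLS} J.~J.~Chong, L.~Lafleche, J.~Lee and C.~Saffirio. Commutator estimates for low-temperature Fermi gases. arXiv:2604.02297.

\bibitem{CLS} J.~J.~Chong, L.~Lafleche and C.~Saffirio. From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials. \emph{J. Eur. Math. Soc.} \textbf{26}, 4923--5007 (2024).

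\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} \textbf{57}, 987--1014 (2004).

\bibitem{EESY} A.~Elgart, L.~Erd\H{o}s, B.~Schlein and H.-T.~Yau. Nonlinear Hartree equation as the mean field limit of weakly coupled fermions. \emph{J. Math. Pures Appl.} \textbf{83}, 1241--1273 (2004).

\bibitem{FM} S.~Fournais and S.~Mikkelsen. An optimal semiclassical bound on commutators of spectral projections with position and momentum operators. \emph{Lett. Math. Phys.} \textbf{110}, 3343--3373 (2020).

\bibitem{FPS1} L.~Fresta, M.~Porta and B.~Schlein. Effective dynamics of extended Fermi gases in the high-density regime. \emph{Comm. Math. Phys.} \textbf{401}, 1701--1751 (2023).

\bibitem{FPS2} L.~Fresta, M.~Porta and B.~Schlein. Effective dynamics of local observables for extended Fermi gases in the high-density regime. arXiv preprint (September 2024).

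\bibitem{FD} J.~Fritz and R.~L.~Dobrushin. Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction. \emph{Comm. Math. Phys.} \textbf{57}, 67--81 (1977).

\bibitem{GNRS} M.~Gebert, B.~Nachtergaele, J.~Reschke and R.~Sims. Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$. arXiv:1912.12552.

\bibitem{GP} F.~Golse and T.~Paul. Empirical measures and quantum mechanics: applications to the mean-field limit. \emph{Comm. Math. Phys.} \textbf{369}, 1021--1053 (2019).

\bibitem{Gr} K.~Gr\"ochenig. Time-frequency analysis of Sj\"ostrand's class. \emph{Rev. Mat. Iberoam.} \textbf{22}, 703--724 (2006).

\bibitem{HLS} B.~Hinrichs, M.~Lemm and O.~Siebert. On Lieb--Robinson bounds for a class of continuum fermions. arXiv:2310.17736.

\bibitem{LLS} M.~Lemm, H.~Lu and H.~P.~Singh. Lieb--Robinson bound for one-dimensional continuum fermions. arXiv:2611.11655.

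\bibitem{LS} M.~Lewin and J.~Sabin. The Hartree and Vlasov equations at positive density. \emph{Comm. Partial Differential Equations} \textbf{45}, 1702--1754 (2020).

\bibitem{LP} P.-L.~Lions and B.~Perthame. Lemmes de moments, de moyenne et de dispersion. \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{314}, 801--806 (1992).

\bibitem{NS} H.~Narnhofer and G.~L.~Sewell. Vlasov hydrodynamics of a quantum mechanical model. \emph{Comm. Math. Phys.} \textbf{79}, 9--24 (1981).

\bibitem{PP} S.~Petrat and P.~Pickl. A new method and a new scaling for deriving fermionic mean-field dynamics. \emph{Math. Phys. Anal. Geom.} \textbf{19}, 3 (2016).

\bibitem{PRSS} M.~Porta, S.~Rademacher, C.~Saffirio and B.~Schlein. Mean field evolution of fermions with Coulomb interaction. \emph{J. Stat. Phys.} \textbf{166}, 1345--1364 (2017).

\bibitem{Ru} D.~Ruelle. Superstable interactions in classical statistical mechanics. \emph{Comm. Math. Phys.} \textbf{18}, 127--159 (1970).

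\bibitem{Sp} H.~Spohn. On the Vlasov hierarchy. \emph{Math. Methods Appl. Sci.} \textbf{3}, 445--455 (1981).

\bibitem{Zw} M.~Zworski. \emph{Semiclassical Analysis}. Graduate Studies in Mathematics \textbf{138}, American Mathematical Society (2012).

\end{thebibliography}
\end{document}
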